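\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\re}{\mathbb{R}}
\newcommand{\ze}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\vcd}{\mathrm{vcd}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\title{$\ell^p$-cohomology and flat rank\\ of CAT(0) spaces and buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

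\begin{document}
\maketitle

\begin{abstract}
We prove that for all large $p$, the top degree in which an unbounded CAT(0) space of bounded geometry has nonzero $\ell^p$-cohomology is its flat rank. This applies to every infinite CAT(0) group, and the analogous statement holds for mapping class groups. For thick regular buildings of any type, the reduced cohomology is nonzero in that degree, and we determine how the critical exponent for vanishing above the rank grows with the thickness.

\vspace*{2mm}\noindent 2020 Mathematics Subject Classification: 20F65, 20F67, 20J06, 51E24, 53C23.

\vspace*{2mm}\noindent Keywords and Phrases: $\ell^p$-cohomology, CAT(0) spaces, buildings, flat rank.
\end{abstract}

\tableofcontents

\section{Introduction}

The flat rank of a cocompact CAT(0) space is the largest dimension of a Euclidean space that embeds isometrically in it. It equals $1$ for unbounded Gromov-hyperbolic spaces, and it is the usual rank for symmetric spaces and affine buildings.

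Gromov proposed in \cite[Section 8]{gromov} that the rank of a semisimple group should be visible in its $\ell^p$-cohomology. These groups are quasi-isometry invariants, and the degrees in which they live may change with $p$. For instance, the cohomology of the real hyperbolic space $\mathbb H^n$ moves from degree $n-1$ down to degree $1$ as $p$ increases \cite{pansu}. We ask where this descent stops for a general space of nonpositive curvature.

The answer is known in three classical settings. For non-elementary hyperbolic groups and large $p$, the cohomology is nonzero exactly in degree $1$ \cite{bourdon-pajot,bourdon}. For symmetric spaces of non-compact type and certain solvable Lie groups, Bourdon and R\'emy showed that the top degree is the rank when $p$ is large \cite{bourdon-remy}. For thick regular affine buildings, L\'opez Neumann obtained the same conclusion for every $p>1$ \cite[Corollary 1.2]{LN}. The proofs rely, respectively, on the metric structure of the boundary, on Lie theory, and on the equality of rank and dimension. We show that none of these is needed.

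\begin{thm}[Theorem \ref{cat0} below]\label{introA}
Let $X$ be an unbounded CAT(0) space of bounded geometry and flat rank $r$. There exists $p_0<\infty$ such that for every $p>p_0$:
\[
\ell^pH^r(X)\neq\{0\},\qquad \ell^pH^k(X)=\{0\}\quad\text{for all } k>r.
\]
\end{thm}

No group action is assumed. In this generality the flat rank is computed in the pointed limits of $X$ (Section \ref{sec-cat0}). The theorem covers all Hadamard manifolds of bounded curvature and all non-compact proper cocompact CAT(0) spaces. Together with the flat plane theorem \cite[III.H.1.5]{BH}, it gives the following.

\begin{cor}
Let $\Gamma$ be an infinite discrete group acting properly and cocompactly on a proper CAT(0) space $X$. For all large $p$,
\[
\max\{k \mid H^k(\Gamma,\ell^p\Gamma)\neq\{0\}\}=\max\{k\mid \re^k \text{ embeds isometrically in } X\}.
\]
In particular, $\Gamma$ is hyperbolic if and only if $H^k(\Gamma,\ell^p\Gamma)=\{0\}$ for all $k\geq2$ and all large $p$.
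\end{cor}

The example of $\mathbb H^n$ shows that $p$ has to be large. The example of $\re^r$ shows that the reduced cohomology may vanish in degree $r$, and that the unreduced cohomology need not vanish in lower degrees. For symmetric spaces of non-compact type, vanishing below the rank was conjectured by Gromov and proved in \cite{BBBS}.

For buildings we can say more. Let $X$ be the Davis realization of a thick regular building with Weyl group $W$. L\'opez Neumann proved that for $p$ close to $1$ the top degree is the virtual cohomological dimension $\vcd_\re(W)$ \cite[Corollary 4.9]{LN}. Our next result describes the other end of the range of exponents.

\begin{thm}[Theorem \ref{buildings} below]\label{introB}
Let $(W,S)$ be a Coxeter system and $r$ the maximal rank of a free abelian subgroup of $W$. There is a constant $C=C(W,S)$ with the following property. If $X$ is the Davis realization of a regular building of type $(W,S)$ and finite thickness $\mathbf q+1$, with $\mathbf q\geq2$, then for every $p>C\log q_{\max}$:
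\[
\ell^p\overline{H^r}(X)\neq\{0\},\qquad \ell^pH^k(X)=\{0\}\quad\text{for all }k>r.
\]
\end{thm}

By Theorem \ref{introA}, the critical exponent
\[
P(X)=\inf\{p_0\geq1\mid \ell^pH^k(X)=\{0\}\text{ for all }k>r\text{ and all }p>p_0\}
\]
is a finite quasi-isometry invariant of unbounded CAT(0) spaces of bounded geometry. For cocompact Fuchsian buildings it is the conformal dimension of the boundary \cite[Corollary 1.3]{LN}. Clais \cite{clais} and L\'opez Neumann \cite[Theorem 1.5]{LN} gave bounds of order $\log q$ for the conformal dimension of hyperbolic buildings. The exponent $P(X)$ obeys such bounds in every rank. Below, $e(W)$ is the exponential growth rate of $(W,S)$.

\begin{cor}[Corollary \ref{growth} below]
In the setting of Theorem \ref{introB}, either $\vcd_\re(W)=r$ and $P(X)=1$, or $\vcd_\re(W)>r$ and
\[
1+\frac{\log q_{\min}}{e(W)}\leq P(X)\leq C\log q_{\max}.
\]
\end{cor}

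The method also reaches groups that are not CAT(0).

\begin{thm}[Theorem \ref{mcg} below]
Let $\Mod_{g,n}$ be the mapping class group of a surface of genus $g$ with $n$ punctures, where $3g-3+n\geq1$. For all large $p$, the top degree of its $\ell^p$-cohomology is $3g-3+n$.
\end{thm}

One mechanism underlies all these statements. By duality, a linear filling inequality says that bounded cocycles have bounded primitives, as in Gersten's work on hyperbolic groups \cite{gersten}. When this holds in all degrees above $r$, it survives the introduction of slowly varying exponential weights. For large $p$ such weights are $p$-summable, which gives the vanishing. The same estimate allows us to truncate a bounded cocycle of degree $r$, and then to repair the truncation with an error that decays exponentially away from the cut. Applied to the volume cocycle of a flat, this produces nonzero classes in degree $r$.

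Linear filling inequalities above the rank were themselves conjectured by Gromov \cite[6.B$_2$]{gromov}. After the sub-Euclidean inequalities of Wenger \cite{wenger}, they were recently proved for integral currents in CAT(0) spaces of finite asymptotic Nagata dimension \cite{peteranderl} and in proper cocompact CAT(0) spaces \cite{cocompact}. They fail in general CAT(0) spaces \cite{stadler}. We only need real coefficients, but we need to dispense with cocompactness and to have constants independent of the thickness. We therefore include a proof of this version, which shares with \cite{cocompact} the use of property A and of radial contraction. The contribution of this article is the passage to finite $p$ and the resulting computation of the top degree.

Section 2 fixes the language of complexes, coarse chains and CAT(0) spaces. Section 3 deduces vanishing and non-vanishing of $\ell^p$-cohomology from linear fillings, and treats mapping class groups. Section 4 supplies the fillings in CAT(0) spaces and completes the proof of Theorem \ref{introA}. Section 5 deals with buildings.

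\textbf{Conventions.} We always have $1<p<\infty$ and $p'=p/(p-1)$. Coefficients are real, and $\|\cdot\|$ without a subscript is the $\ell^1$-norm. Coxeter groups are infinite and finitely generated.

\section{$\ell^p$-cohomology and CAT(0) spaces}

This section contains standard material, in the form in which we will use it.

\subsection{$\ell^p$-cohomology and linear fillings}

Let $K$ be a connected simplicial complex, and give its vertex set $V$ the edge-path metric $d$. We say that $K$ has \emph{bounded geometry} if the number of simplices containing a vertex is uniformly bounded. It is \emph{uniformly acyclic} if for every $R$ there is $R'$ such that every reduced cycle in a ball of radius $R$ bounds in the concentric ball of radius $R'$. A \emph{model} is a complex with both properties. A model of a metric space $X$ is a model quasi-isometric to $X$.

We write $C_k(K)$ for the finitely supported oriented chains, and $\dd$ for the coboundary operator. The space $\ell^pH^k(K)$ is the quotient of the space of $p$-summable $k$-cocycles by the coboundaries of $p$-summable cochains. Dividing by the closure of these coboundaries gives the reduced space $\ell^p\overline{H^k}(K)$. Quasi-isometric models have isomorphic reduced and unreduced cohomology \cite{gromov,bourdon-pajot}, \cite[Theorem 2.3]{LN}. We may thus define the $\ell^p$-cohomology of a space using any of its models. If a discrete group $\Gamma$ acts properly and cocompactly on a contractible model $K$, then $\ell^pH^*(K)=H^*(\Gamma,\ell^p\Gamma)$ \cite[Proposition 2.4]{LN}.

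The \emph{incidence graph} of $K$ has the simplices of $K$ as vertices, each simplex being joined to its faces of codimension $1$. We denote its path metric by $\delta$, and by $\Delta\geq2$ a bound for its degrees. It is quasi-isometric to $V$, and its spheres of radius $j$ have at most $\Delta^j$ elements.

\begin{defn}
Let $r\geq1$ and $A\geq1$. The complex $K$ has \emph{linear fillings above degree $r$}, with constant $A$, if for all $k>r$ and $c\in C_k(K)$ there is $c'\in C_k(K)$ with $\partial c'=\partial c$ and $\|c'\|\leq A\|\partial c\|$.
\end{defn}

To check this, it suffices to find for each $c$ a chain $c'$ such that
\begin{equation}\label{half}
\partial c'=\partial c,\qquad \|c'\|\leq\tfrac12\|c\|+C\|\partial c\|.
\end{equation}
Indeed, if $\partial c\neq0$, finitely many iterations give the constant $A=2C+1$.

\subsection{Coarse chains}

For a metric space $Z$, let $\CC_*(Z)$ be the oriented chain complex of the full simplex on $Z$. Thus $\CC_k(Z)$ is the $(k+1)$-th exterior power of the vector space with basis $Z$, and $[x_0,\dots,x_k]=0$ if two entries coincide. The \emph{mesh} of a chain is the largest diameter of a simplex in its support. Every map $f$ induces a chain map $f_*$ of norm at most $1$.

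Given two maps $f,g:Z\to Z'$, order $Z$ and set, for $x_0<\dots<x_k$,
\[
H[x_0,\dots,x_k]=\sum_{i=0}^k(-1)^i[fx_0,\dots,fx_i,gx_i,\dots,gx_k].
\]
We call $H$ the \emph{prism from $f$ to $g$}. It satisfies $\partial H+H\partial=g_*-f_*$ and has norm at most $k+1$ in degree $k$. The vertices of $H\sigma$ lie in $f(\sigma)\cup g(\sigma)$.

We view $C_*(K)$ as a subcomplex of $\CC_*(V)$. A linear map between these spaces is \emph{controlled} if, for each simplex $\sigma$, the norm of its image and the distance from $\sigma$ to each vertex of its image are bounded in terms of the dimension and diameter of $\sigma$.

\begin{lem}\label{straight}
Let $K$ be a model.\\
1. There are a controlled chain map $\st:\CC_*(V)\to C_*(K)$, equal to the identity on $C_*(K)$, and a controlled map $J:\CC_*(V)\to\CC_{*+1}(V)$ with $\Id-\st=\partial J+J\partial$.\\
2. Every controlled, augmentation-preserving chain map from $C_*(K)$ to itself is homotopic to the identity by a controlled homotopy.
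\end{lem}

\begin{proof}
There are finitely many isomorphism types of pairs of concentric balls with given radii. Hence a reduced cycle $z$ in a ball of radius $R$ bounds a chain of norm at most $C(R)\|z\|$ in the ball of radius $R'$. By induction on the degree, define $\st\sigma$, for $\sigma$ not in $K$, as such a filling of $\st\partial\sigma$. Set $J=0$ in degree $0$, and let $J\sigma$ be the cone from a vertex of $\sigma$ over the cycle $\sigma-\st\sigma-J\partial\sigma$. For a chain map $\Phi$ as in 2, define the homotopy $H\sigma$ as a filling of $\sigma-\Phi\sigma-H\partial\sigma$ of the same kind.
\end{proof}

\subsection{Bounded geometry and flat rank}\label{sec-cat0}

A CAT(0) space $X$ has \emph{bounded geometry} if it contains a subset $N$ such that every point is within a fixed distance of $N$, and $\sup_x|N\cap B(x,R)|<\infty$ for every $R$. After shrinking the metric, every point is within distance $1$ of $N$.

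The nerve of the cover by the open balls $B(z,2)$, $z\in N$, is then a model of $X$. Indeed, the traces of these balls on an open ball $B(x,R)$ are convex, so their nerve is contractible. This subcomplex has its vertices in $B(x,R+2)$ and contains every simplex with vertices in $B(x,R-2)$. If a discrete group acts properly and cocompactly, we can take $N$ to be an orbit, and the group acts on the model.

\begin{defn}
The \emph{flat rank} of a family $\XX$ of CAT(0) spaces is the supremum of the integers $m$ such that $\re^m$ embeds isometrically in an ultralimit of pointed members of $\XX$, with no rescaling. The flat rank of $X$ is that of $\{X\}$.
\end{defn}

If $X$ is proper and cocompact, all these ultralimits are isometric to $X$, and we recover the usual notion. If $X$ is unbounded, its flat rank is at least $1$. If $X$ has bounded geometry, its flat rank is finite, because the $3$-separated subsets of balls of radius $4$ have bounded cardinality.

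\section{From linear fillings to $\ell^p$-cohomology}

In Sections 3.1 to 3.3, $K$ is a model with linear fillings above degree $r\geq1$, with constant $A$. We set
\begin{equation}\label{constants}
\eta=\log\Big(1+\frac{1}{6A(\dim K+1)}\Big),\qquad p_0=\frac{\log\Delta}{\eta}.
\end{equation}
For $p>p_0$, the sum $M_p=\sum_{j\geq0}\Delta^je^{-p\eta j}$ is finite.

\subsection{Weighted primitives and vanishing}

A \emph{slow weight} is a positive function $w$ on the set of all simplices of $K$ such that $\log w$ is $\eta$-Lipschitz for $\delta$. The next proof conjugates $\partial$ by such a weight, in the manner of the Combes--Thomas estimate in spectral theory.

\begin{prop}\label{weighted}
Let $w$ be a slow weight, $k>r$, and $\alpha$ a $k$-cocycle with $|\alpha|\leq w$. Then $\alpha=\dd\beta$ for a cochain $\beta$ with $|\beta|\leq2Aw$.
\end{prop}

\begin{proof}
Write $wc$ for the pointwise product of $w$ and a chain $c$. If $\tau$ is a codimension $1$ face of $\sigma$, then $|w(\sigma)-w(\tau)|\leq(e^\eta-1)w(\sigma)$. By the choice of $\eta$, every finitely supported chain satisfies
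\begin{equation}\label{commutator}
\|\partial(wc)-w\partial c\|\leq\frac1{6A}\|wc\|.
\end{equation}
Let $c\in C_k(K)$. Choose $c_1$ with $\partial c_1=\partial(wc)$ and $\|c_1\|\leq\min\{\|wc\|,A\|\partial(wc)\|\}$. The cycle $wc-c_1$ is a boundary. By the filling inequality in degree $k+1$, we have $wc-c_1=\partial b$ with $\|b\|\leq2A\|wc\|$. The chain $c'=c-\partial(b/w)$ satisfies
\[
wc'=c_1+\big(\partial b-w\partial(b/w)\big).
\]
Applying \eqref{commutator} to $c$ and to $b/w$, we obtain
\[
\|wc'\|\leq A\|w\partial c\|+\tfrac16\|wc\|+\tfrac1{6A}\|b\|\leq A\|w\partial c\|+\tfrac12\|wc\|.
\]
Passing from $c$ to $c'$ changes neither $\partial c$ nor $\alpha(c)$, and $|\alpha(c')|\leq\|wc'\|$. Iterating, we get
\[
|\alpha(c)|\leq2A\|w\partial c\|.
\]
So $\partial c\mapsto\alpha(c)$ is a well-defined linear form on $\partial C_k(K)$. The Hahn--Banach theorem extends it to a form $\beta$ on $C_{k-1}(K)$ with $|\beta(z)|\leq2A\|wz\|$ for all $z$.
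\end{proof}

\begin{thm}\label{vanishing}
We have $\ell^pH^k(K)=\{0\}$ for all $k>r$ and $p>p_0$.
\end{thm}

\begin{proof}
Let $\alpha\neq0$ be a $p$-summable $k$-cocycle. The function
\[
w(\sigma)=\sup_\tau|\alpha(\tau)|e^{-\eta\delta(\sigma,\tau)}
\]
is a slow weight with $|\alpha|\leq w$. Bounding the supremum in $w(\sigma)^p$ by a sum gives $\|w\|_p^p\leq M_p\|\alpha\|_p^p$. Hence the primitive given by Proposition \ref{weighted} is $p$-summable.
\end{proof}

\subsection{Non-vanishing in degree $r$}

In degree $r$, Proposition \ref{weighted} becomes a way of constructing cocycles.

\begin{lem}\label{repair}
Let $a$ be a finitely supported $r$-cochain, $U=\supp\dd a$ and $B=2A(r+2)\|a\|_\infty$. There is an $r$-cocycle $\alpha$ such that
\[
|\alpha(\sigma)-a(\sigma)|\leq Be^{-\eta\delta(\sigma,U)}\quad\text{for every $r$-simplex }\sigma.
\]
In particular, $\|\alpha-a\|_p^p\leq B^pM_p|U|$ for $p>p_0$.
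\end{lem}

\begin{proof}
If $U$ is empty, take $\alpha=a$. Otherwise the cocycle $\dd a$ is dominated by the slow weight $(r+2)\|a\|_\infty e^{-\eta\delta(\cdot,U)}$. Take $\alpha=a-\beta$, where $\beta$ is the primitive of $\dd a$ given by Proposition \ref{weighted}.
\end{proof}

We will apply this to truncations. Given an $r$-cocycle $\alpha_0$, an $r$-chain $c$ and an integer $D\geq1$, the \emph{$D$-truncation of $\alpha_0$ around $c$} is the cochain $a$ that equals $\alpha_0$ where $\delta(\cdot,\supp c)\leq D$ and vanishes elsewhere. A simplex in the support of $\dd a$ has faces on both sides of the cut, so
\begin{equation}\label{cut}
D\leq\delta(\sigma,\supp c)\leq D+1\quad\text{for all }\sigma\in\supp\dd a.
\end{equation}

We say that $K$ \emph{contains uniform $r$-cubes} if there is $\lambda\geq1$ such that for every $R$ there is a map $\psi:\{-R,\dots,R\}^r\to V$ with
\[
\lambda^{-1}|t-t'|-\lambda\leq d(\psi t,\psi t')\leq\lambda|t-t'|+\lambda.
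\]

\begin{thm}\label{nonvanishing}
If $K$ contains uniform $r$-cubes, then $\ell^pH^r(K)\neq\{0\}$ for all $p>p_0$.
\end{thm}

\begin{proof}
Implicit constants in this proof are independent of $R$. Define $\pi:V\to\re^r$ by
\begin{equation}\label{mcshane}
\pi_i(v)=\inf_t\big(t_i+\lambda d(v,\psi t)\big),\qquad i=1,\dots,r.
\end{equation}
Each $\pi_i$ is $\lambda$-Lipschitz, and $t_i-\lambda^2\leq\pi_i(\psi t)\leq t_i$. Integrating the volume form over affine simplices defines a cocycle $\omega$ on $\CC_r(\re^r)$. Then $\alpha_0=\omega\circ\pi_*$ is a cocycle on $\CC_r(V)$, bounded on simplices of bounded diameter, and in particular on $K$.

Let $Q$ be the fundamental chain of the standard triangulation of $[-R,R]^r$ with vertices in $\ze^r$, and set $c=\st\psi_*Q$. The norm of $c$ and the cardinality of its support are $O(R^r)$. The chain $\partial c=\st\psi_*\partial Q$ is supported on $O(R^{r-1})$ simplices. Its coefficients are bounded, because $\psi$ is a quasi-isometric embedding. If $H$ is the prism from the identity to $\pi\psi$, then
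\begin{equation}\label{degree}
\alpha_0(c)=\omega(Q)+\omega(H\partial Q)-\alpha_0(J\psi_*\partial Q).
\end{equation}
Thus $\alpha_0(c)=(2R)^r+O(R^{r-1})$.

Let $a$ be the $D$-truncation of $\alpha_0$ around $c$, and let $\alpha$ be the cocycle given by Lemma \ref{repair}. By \eqref{cut}, we have $|\alpha(c)-\alpha_0(c)|\leq Be^{-\eta D}\|c\|$, where $B$ is bounded independently of $D$ and $R$. We can therefore fix $D$ so that $\alpha(c)\geq R^r$ for all large $R$. With $D$ fixed, the supports of $a$ and $\dd a$ have $O(R^r)$ elements, so $\|\alpha\|_p=O(R^{r/p})$.

Suppose that $\ell^pH^r(K)=\{0\}$. By the open mapping theorem, $\alpha=\dd\beta$ with $\|\beta\|_p=O(R^{r/p})$. Then
\[
R^r\leq\alpha(c)=\beta(\partial c)\leq\|\beta\|_p\|\partial c\|_{p'}=O\big(R^{r/p+(r-1)/p'}\big)=O\big(R^{r-1/p'}\big),
\]
which is impossible for large $R$.
\end{proof}

\subsection{Non-vanishing of reduced cohomology}

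To detect a reduced class we need a $p'$-summable cycle. Fix a vertex $o$, and a compactly supported smooth $r$-form on $\re^r$ of integral $1$. Integration of this form over affine simplices defines a cocycle $\omega_0$ on $\CC_r(\re^r)$.

\begin{prop}\label{reduced}
Let $p>p_0$, let $z$ be a $p'$-summable $r$-cycle of $K$, and let $\pi:V\to\re^r$ be Lipschitz. Assume that:\\
(a) the $\ell^1$-norm of the restriction of $z$ to $B(o,R)$ grows at most polynomially in $R$;\\
(b) there is $\lambda\geq1$ such that $|\pi(v)|\geq\lambda^{-1}d(o,v)-\lambda$ for every vertex $v$ of $\supp z$;\\
(c) the sum $\omega_0(\pi_*z)$, which is finite by (b), is nonzero.\\
Then $\ell^p\overline{H^r}(K)\neq\{0\}$.
\end{prop}

\begin{proof}
Let $a$ be the $D$-truncation of the bounded cocycle $\omega_0\circ\pi_*$ around $z$. A simplex of $\supp a$ is mapped by $\pi$ into a fixed bounded set, and lies within distance $O(D)$ of a vertex $v$ of $\supp z$. Hence $|\pi(v)|=O(D)$, and $d(o,v)=O(D)$ by (b). So $\supp a$ and $U=\supp\dd a$ lie in the set where $\delta(o,\cdot)\leq C_1D$, for some $C_1$ independent of $D$. Lemma \ref{repair} gives a $p$-summable cocycle $\alpha$ with
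\[
|\alpha(z)-\omega_0(\pi_*z)|\leq B\sum_\sigma|z(\sigma)|e^{-\eta\delta(\sigma,U)},
\]
where $B$ is bounded independently of $D$. By (a) and \eqref{cut}, the terms with $\delta(o,\sigma)\leq2C_1D$ contribute at most $e^{-\eta D}$ times a polynomial in $D$. For the other terms, $\delta(\sigma,U)\geq\delta(o,\sigma)/2$, so their sum is bounded by the tail of a convergent series. Hence $\alpha(z)\neq0$ for large $D$. Pairing with $z$ is continuous on $\ell^p$ and kills coboundaries of $p$-summable cochains, so the reduced class of $\alpha$ is nonzero.
\end{proof}

\subsection{Application to mapping class groups}

\begin{thm}\label{mcg}
Let $r=3g-3+n\geq1$. For all large $p$, we have $\ell^pH^r(\Mod_{g,n})\neq\{0\}$ and $\ell^pH^k(\Mod_{g,n})=\{0\}$ for all $k>r$.
\end{thm}

\begin{proof}
Some torsion-free subgroup $\Gamma$ of finite index has a finite simplicial classifying space \cite{ivanov}. Its universal cover $K$ is a model. It contains uniform $r$-cubes, since the Dehn twists about the curves of a pants decomposition generate an undistorted copy of $\ze^r$ \cite{FLM}. By Theorems \ref{vanishing} and \ref{nonvanishing}, it remains to check \eqref{half} for $r<k\leq\dim K$. This is a real-coefficient form of the self-improvement principle of \cite{peteranderl}, and rests on two known facts.

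First, $V$ has finite Assouad--Nagata dimension \cite{hume}. The associated partitions of unity give a constant $\lambda$ and, for each $R\geq1$, probability measures $\mu_x$ on $V$ such that $\mu_x$ is supported in $B(x,\lambda R)$ and $\|\mu_x-\mu_y\|\leq\lambda/R$ for adjacent vertices $x,y$. The formula
\[
M[x_0,\dots,x_j]=\mu_{x_0}\wedge\dots\wedge\mu_{x_j}=\mu_{x_0}\wedge(\mu_{x_1}-\mu_{x_0})\wedge\dots\wedge(\mu_{x_j}-\mu_{x_0})
\]
defines a chain map $M:C_*(K)\to\CC_*(V)$. It has norm at most $(\lambda/R)^k$ in degree $k$, and its values have mesh at most $2\lambda R+1$.

Second, Behrstock and Dru\c tu \cite{BD} showed that a $j$-sphere of volume $O(R^j)$ in $K$ bounds a ball of volume $O(R^{j+1})$, and of volume $o(R^{j+1})$ if $j\geq r$. Map the full simplex on $V$ to $K$, one skeleton at a time, using geodesics for the edges and balls of least volume for the higher faces. We do this equivariantly, which is possible because $\Gamma$ acts freely on the nonempty finite subsets of $V$. The induced chain map $\Psi:\CC_*(V)\to C_*(K)$ is controlled. It sends $k$-simplices of diameter $O(R)$ to chains of norm $o(R^k)$.

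For large $R$, the map $\Psi M$ therefore has norm at most $1/2$ in degree $k$. Lemma \ref{straight} gives a controlled $H$ with $\Id-\Psi M=\partial H+H\partial$. Then $c'=\Psi Mc+H\partial c$ satisfies \eqref{half}.
\end{proof}

\section{Top degree $\ell^p$-cohomology of CAT(0) spaces}

We now verify the filling hypothesis for CAT(0) spaces. We cut a chain into bounded pieces and push each piece towards one of its points. The part that does not collapse acquires a family of almost parallel segments. We then repeat the operation transversally to these segments. Each repetition adds a flat direction, so the process ends after at most $r+1$ steps. This induction is modelled on the one used by Adams and Ballmann for amenable groups \cite{AB}.

\subsection{Random partitions}

\begin{defn}
A family $\XX$ of metric spaces has \emph{sparse partitions} if for every $\theta>0$ there is $D$ with the following property. Every finite subset of a member of $\XX$ has a random partition into pieces of diameter at most $D$, in which any two points at distance at most $1$ are separated with probability at most $\theta$.
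\end{defn}

This is a form of Yu's property A. The next proof compares two random walks through their Hellinger affinity, as in Kakutani's theorem on product measures.

\begin{prop}\label{partitions}
An unbounded CAT(0) space $X$ of bounded geometry has sparse partitions.
\end{prop}

\begin{proof}
Shrinking the metric only strengthens the conclusion, so we assume that every point is within distance $1$ of $N$. For $u\in X$, let $\xi_u\in\ell^2(N)$ be the unit vector proportional to $z\mapsto\max\{2-d(z,u),0\}$. The latter function has norm at least $1$ and support of bounded cardinality, so $u\mapsto\xi_u$ is Lipschitz.

For $x\in X$, we define the \emph{$x$-walk} on $N$. If $d(z,x)\geq3$, let $u(z,x)$ be the point of $[z,x]$ at distance $3$ from $z$, and jump from $z$ to $z'$ with probability $\xi_{u(z,x)}(z')^2$. Otherwise, stop. Each jump decreases the distance to $x$ by at least $1$ and at most $5$.

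Let $F\subset X$ be finite and $R\geq10$. Start all walks at a point $o\in N$ with $d(o,F)>2R$. For $x\in F$, let $\nu_x(z)$ be the probability that the $x$-walk visits $z$ if $R\leq d(z,x)\leq2R$, and let $\nu_x(z)=0$ otherwise. Then $\|\nu_x\|\geq\lfloor R/5\rfloor$.

Let $x,y\in F$ with $d(x,y)\leq1$. Stop both walks when they first enter the closed ball $\overline B(x,R-2)$. This affects neither $\nu_x$ nor $\nu_y$. For $z$ outside this ball, convexity of the metric gives $d(u(z,x),u(z,y))\leq6/d(z,x)$, hence
\[
1-\langle\xi_{u(z,x)},\xi_{u(z,y)}\rangle=\tfrac12\|\xi_{u(z,x)}-\xi_{u(z,y)}\|_2^2\leq C\,d(z,x)^{-2}.
\]
Let $\mathbb P_x^z$ and $\mathbb P_y^z$ be the laws of the stopped paths issued from $z$, and set $I(z)=\sum_\gamma(\mathbb P_x^z(\gamma)\mathbb P_y^z(\gamma))^{1/2}$. In the ball, $I=1$. Outside it, $I(z)=\sum_{z'}\xi_{u(z,x)}(z')\xi_{u(z,y)}(z')I(z')$, so
\[
1-I(z)\leq C\,d(z,x)^{-2}+\max_{z'}(1-I(z')),
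\]
where $z'$ ranges over the possible jumps of the $x$-walk. Therefore
\[
1-I(o)\leq C\sum_{j\geq0}(R-2+j)^{-2}=O(1/R).
\]
By the Cauchy--Schwarz inequality, $\|\mathbb P^o_x-\mathbb P^o_y\|\leq2(2-2I(o))^{1/2}=O(R^{-1/2})$.

A path of either walk has at most $R+1$ points in the corresponding annulus. A path that is possible for both walks has at most $6$ points lying in exactly one of the two annuli. Hence
\[
\|\nu_x-\nu_y\|\leq6+(R+1)\|\mathbb P^o_x-\mathbb P^o_y\|=O(R^{1/2}).
\]
So the probability measures $\mu_x=\nu_x/\|\nu_x\|$ satisfy $\|\mu_x-\mu_y\|=O(R^{-1/2})$, with a constant that depends only on $X$.

We finish with the rounding scheme of Kleinberg and Tardos \cite{KT}. Let $E$ be the union of the supports of the $\mu_x$, $x\in F$. Let $(z_i,t_i)_{i\geq1}$ be independent and uniform in $E\times[0,1]$. Label $x$ by $z_i$, where $i$ is the first index with $t_i<\mu_x(z_i)$. Points with the same label are at distance at most $4R$. The labels of $x$ and $y$ agree if the first index accepted by one of them is accepted by both. This fails with probability at most $\|\mu_x-\mu_y\|$, which is less than $\theta$ for large $R$.
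\end{proof}

\subsection{Frames of almost parallel flats}

\begin{defn}
Let $F$ be a finite subset of a CAT(0) space $X$. An \emph{$m$-frame of size $n$} on $F$ is a family of maps $\Theta_x:[-n,n]^m\to X$, $x\in F$, such that for all $x,y,t,t'$:
\[
\big|d(\Theta_x(t),\Theta_x(t'))-|t-t'|\big|\leq1/n,\qquad d(\Theta_x(t),\Theta_y(t))\leq d(x,y)+m.
\]
Its \emph{base map} is $f(x)=\Theta_x(0)$.
\end{defn}

Sizes are positive integers. The inclusion of $F$ in $X$ is a $0$-frame of every size. The next lemma describes the flow towards one of the almost flat cubes of a frame.

\begin{lem}\label{frames}
Given $m,n',D$, there is $n$ with the following property. Let $\Theta$ be an $m$-frame of size $n$ on a set $F$ of diameter at most $D$, with base map $f$, and let $z\in F$. There are maps $\tau:F\to[-n,n]^m$, $h:F\to[0,\infty)$ and $G_x:[-n',n']^m\times[0,\infty)\to X$, $x\in F$, such that:\\
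(i) $|\tau x-\tau y|$, $|h(x)-h(y)|$ and $d(G_x(t,u),G_y(t,u))$ are at most $d(x,y)+m+1$;\\
(ii) on $[-n',n']^m\times[0,h(x)]$, the map $G_x$ changes Euclidean distances by at most $1/n'$;\\
(iii) the path $u\mapsto G_x(0,u)$ is $1$-Lipschitz, starts at $f(x)$, and equals $\Theta_z(\tau x)$ for $u\geq h(x)$.
\end{lem}

\begin{proof}
Choose $\tau x$ to minimize $t\mapsto d(f(x),\Theta_z(t))$ up to $1/n$, and set $h(x)=d(f(x),\Theta_z(\tau x))$. Then $|\tau x|\leq2(D+m+1)$. For $n\geq n'+2(D+m+1)$, let $G_x(t,\cdot)$ be the unit speed geodesic from $\Theta_x(t)$ to $\Theta_z(t+\tau x)$, extended by a constant. This gives (iii). The lengths of these geodesics are bounded in terms of $D$ and $m$, so only a bounded range of $u$ matters.

Suppose that (i) or (ii) fails for a sequence of frames with $n\to\infty$, at points $x_n,y_n$. Take an ultralimit based at the points $f(z_n)$. It is a CAT(0) space, in which the three cubes converge to isometric embeddings $\Theta_x,\Theta_y,\Theta_z$ of $\re^m$ at bounded distance from each other. Apply the product decomposition theorem for parallel lines \cite[II.2.14]{BH} $m$ times. The three flats lie in a convex subset $\re^m\times Y$, in which
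\[
\Theta_v(t)=(t+a_v,b_v)\quad\text{for }v=x,y,z,\qquad a_z=0.
\]
In the limit we thus have $\tau x=a_x$, $h(x)=d(b_x,b_z)$ and
\[
G_x(t,u)=(t+a_x,\varphi_u(b_x)),
\]
and likewise for $y$. Here $\varphi_u$ moves each point of $Y$ a distance $u$ towards $b_z$, stopping on arrival. This map is $1$-Lipschitz, by comparison with the corresponding map of the Euclidean plane. So in the limit the three quantities in (i) are at most $d(\Theta_x(0),\Theta_y(0))\leq\lim d(x_n,y_n)+m$, and (ii) holds with no error. This is a contradiction.
\end{proof}

\subsection{Fillings above the flat rank}

\begin{prop}\label{coarsefill}
Let $\XX$ be a family of CAT(0) spaces with sparse partitions and flat rank at most $r$, and let $k>r\geq1$. There is $s>0$ with the following property. For every $\eps>0$ there is $C$ such that, for all $X\in\XX$ and all $c\in\CC_k(X)$ of mesh at most $1$,
\[
\Fill(\partial c)\leq\eps\|c\|+C\|\partial c\|.
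\]
Here $\Fill(\zeta)$ is the infimum of the norms of the chains of mesh at most $s$ with boundary $\zeta$.
\end{prop}

\begin{proof}
We begin with Euclidean spaces. For $m\leq r$, a tiling by staggered bricks partitions $\re^m$ into uniformly bounded sets, so that every set of diameter at most $r+2$ meets at most $m+1$ of them. Let $v$ collapse each brick to one of its points. If $b\in\CC_k(\re^m)$ has mesh at most $r+2$, then $v_*b=0$, because $k>m$. Using the prism $H$ from $v$ to the identity, we get
\begin{equation}\label{euclid}
\partial b=\partial(H\partial b),\qquad\|H\partial b\|\leq k\|\partial b\|.
\end{equation}
The mesh of $H\partial b$ is at most some $s_0=s_0(r)$. We set $s=\max\{s_0+1,r+3\}$.

\begin{claim}
Let $0\leq m\leq r+1$ and $\eps>0$. There are $n$ and $C$ such that
\[
\Fill(\partial f_*c)\leq\eps\|c\|+C\|\partial c\|
\]
whenever $F$ is a finite subset of some $X\in\XX$, $f$ is the base map of an $m$-frame of size $n$ on $F$, and $c\in\CC_k(F)$ has mesh at most $1$.
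\end{claim}

The proposition is the case $m=0$. We argue by descending induction on $m$. For $m=r+1$ and large $n$, there is no frame on a nonempty set, by the assumption on the flat rank. Let $m\leq r$, and let $n'$ and $C'\geq k$ be given by the claim for $m+1$ and $\eps/3$. We choose further constants in the following order:
\begin{itemize}
\item an integer $L$ such that $\theta'=(n'+r+2)/L$ satisfies $\theta'(1+(k+1)C')\leq\eps/3$;
\item $C=C'+k(n'+L)$, and $\theta>0$ such that $\theta(1+(k+1)C)\leq\eps/3$;
\item a diameter $D$ for partitions with separation probability at most $\theta/k$;
\item the size $n$ given by Lemma \ref{frames} for $m,n',D$.
\end{itemize}

\noindent\textit{Sets of diameter at most $D$.} Assume that $F$ has diameter at most $D$, and take $z,\tau,h,G$ from Lemma \ref{frames}. Given $T\in\{n'+1,\dots,n'+L\}$, set
\[
F^-=\{x\mid h(x)\leq T\},\qquad F^+=\{x\mid h(x)\geq T+n'\}.
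\]
Write $c=c^-+c^++c^0$, where $c^\pm$ collects the simplices contained in $F^\pm$. By (i), $h$ varies by at most $r+2$ on a simplex of $c$. So each simplex belongs to $c^0$ for at most $n'+r+2$ values of $T$, and we can choose $T$ with $\|c^0\|\leq\theta'\|c\|$. Since $F^-$ and $F^+$ are disjoint,
\[
\|\partial c^-\|+\|\partial c^+\|=\|\partial c-\partial c^0\|\leq\|\partial c\|+(k+1)\theta'\|c\|.
\]
Let $g(x)=G_x(0,T)$. We have four estimates:
\begin{align*}
\Fill(\partial g_*c^-)&\leq k\|\partial c^-\|, &
\Fill(\partial g_*c^+)&\leq\tfrac\eps3\|c^+\|+C'\|\partial c^+\|,\\
\Fill(\partial g_*c^0)&\leq\theta'\|c\|, &
\Fill(\partial f_*c-\partial g_*c)&\leq kT\|\partial c\|.
\end{align*}
For the first, note that $g=\Theta_z\circ\tau$ on $F^-$. Apply \eqref{euclid} to $\tau_*c^-$, project the resulting filling to the cube $[-n,n]^m$, and map it by $\Theta_z$. The second is the induction hypothesis: by (i) and (ii), the maps $(t,u)\mapsto G_x(t,T+u)$ form an $(m+1)$-frame of size $n'$ on $F^+$, with base map $g$. For the third, $g_*c^0$ is itself a filling. For the fourth, apply to $\partial c$ the prisms between the maps $x\mapsto G_x(0,j)$ and $x\mapsto G_x(0,j+1)$, for $0\leq j<T$. The resulting chains have mesh at most $r+3$.

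Adding these estimates and using the choice of $L$, we find
\begin{equation}\label{piece}
\Fill(\partial f_*c)\leq\tfrac{2\eps}3\|c\|+C\|\partial c\|.
\end{equation}

\noindent\textit{General sets.} The random partition of $F$ cuts a given simplex of $c$ with probability at most $\theta$. So there is a partition into sets $F_i$ of diameter at most $D$ such that $c=\sum_ic_i+c^{\mathrm{cut}}$, where $c_i$ collects the simplices contained in $F_i$ and $\|c^{\mathrm{cut}}\|\leq\theta\|c\|$. As before, $\sum_i\|\partial c_i\|\leq\|\partial c\|+(k+1)\theta\|c\|$. Applying \eqref{piece} to each $c_i$ gives
\[
\Fill(\partial f_*c)\leq\Big(\tfrac{2\eps}3+\theta+(k+1)C\theta\Big)\|c\|+C\|\partial c\|\leq\eps\|c\|+C\|\partial c\|.\qedhere
\]
\end{proof}

\begin{cor}\label{fill}
Let $\XX$ be as in Proposition \ref{coarsefill}. Let $K$ be a model, and $\iota:V\to X$ a quasi-isometry to a member of $\XX$ that sends simplices to sets of diameter at most $1$. Then $K$ has linear fillings above degree $r$. The constant depends only on $\XX$, on $\dim K$, on the quasi-isometry constants and on the bounds for $\st$.
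\end{cor}

\begin{proof}
Let $\kappa$ be a quasi-inverse of $\iota$, and $H$ the prism from $\kappa\iota$ to the identity. Given $c\in C_k(K)$ with $k>r$, choose $b$ of mesh at most $s$ with $\partial b=\partial\iota_*c$ and $\|b\|\leq2\eps\|c\|+C\|\partial c\|$. Then $c'=\st(\kappa_*b+H\partial c)$ satisfies $\partial c'=\partial c$ and $\|c'\|\leq C_1(\|b\|+\|\partial c\|)$. The constant $C_1$ does not depend on $\eps$, because $s$ does not. Taking $\eps=1/(4C_1)$ gives \eqref{half}.
\end{proof}

\begin{thm}\label{cat0}
Let $X$ be an unbounded CAT(0) space of bounded geometry and flat rank $r$. There is $p_0<\infty$ such that for all $p>p_0$ we have $\ell^pH^r(X)\neq\{0\}$ and $\ell^pH^k(X)=\{0\}$ for all $k>r$.
\end{thm}

\begin{proof}
Let $K$ be a model of $X$. After rescaling $X$, Proposition \ref{partitions} and Corollary \ref{fill} show that $K$ has linear fillings above degree $r$. Since $\re^r$ embeds in an ultralimit of $X$, every finite subset of $\re^r$ maps to $X$ with distances changed by at most $1$. So $K$ contains uniform $r$-cubes. Theorems \ref{vanishing} and \ref{nonvanishing} now apply.
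\end{proof}

\section{Critical exponents of buildings}

Fix a Coxeter system $(W,S)$, with word length $l$, and let $r$ be the maximal rank of a free abelian subgroup of $W$. The Davis realization $X$ of a building of type $(W,S)$ is the flag complex of its poset of spherical residues. It carries a CAT(0) metric \cite{davis}, which we scale so that simplices have diameter at most $1$. We denote by $\Sigma$ the Davis complex of $W$ and by $d_W$ the $W$-valued distance. Given a base chamber $c_0$, the retraction $\rho(c)=d_W(c_0,c)$ induces a dimension-preserving simplicial map $\rho:X\to\Sigma$.

The building is regular of thickness $\mathbf q+1$ if each panel of type $s$ has $q_s+1$ chambers. The extreme values of the $q_s$ are $q_{\min}$ and $q_{\max}$. In this case $|\rho^{-1}(w)|=q_w$, the product of the $q_s$ along a reduced word for $w$.

Write $u\leq w$ if $l(w)=l(u)+l(u^{-1}w)$. If $u\leq\rho(c)$, there is a unique chamber $c'$ with $\rho(c')=u$ and $d_W(c',c)=u^{-1}\rho(c)$. We call it the \emph{$u$-ancestor} of $c$.

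\subsection{Fillings independent of the thickness}

The following lemma goes back to Dymara and Schick \cite{DS}. We prove it to show that the bound does not depend on the building.

\begin{lem}\label{components}
If $U\subset W$ has diameter at most $D$, then every gallery-connected set of chambers in $\rho^{-1}(U)$ has diameter bounded in terms of $(W,S)$ and $D$.
\end{lem}

\begin{proof}
Every subset of $(W,\leq)$ that has an upper bound has a least one \cite[Theorem 3.2.1]{BB}. The map $x\mapsto wx$ is an order-reversing bijection from $[1,w^{-1}]$ to $[1,w]$, and the ball of radius $L$ about $1$ has finitely many subsets. Hence there is $L^*$, independent of $w$, such that:
\begin{quote}
$(*)$ the elements of $[1,w]$ within distance $L$ of $w$ have a common lower bound within distance $L^*$ of $w$.
\end{quote}
It follows by induction on $j$ that two elements $w,w'$ at distance $j$ have a common lower bound $u$, at a distance from $w$ bounded in terms of $j$. Indeed, on replacing $w'$ by a neighbour $w''$, we keep $u$ if $w''\geq w'$. Otherwise we apply $(*)$ to the elements $u,w''$ of $[1,w']$. Fixing $w\in U$ and applying $(*)$ once more, we obtain a lower bound $u$ of the whole $1$-neighbourhood of $U$, at bounded distance from $U$.

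Two adjacent chambers in $\rho^{-1}(U)$ both have the same $u$-ancestor as the projection of $c_0$ to their common panel. So all chambers of a gallery-connected subset share their $u$-ancestor, and they lie at bounded distance from it.
\end{proof}

\begin{prop}\label{uniform}
The Davis realizations of the buildings of type $(W,S)$ with bounded thickness have linear fillings above degree $r$, with a constant depending only on $(W,S)$.
\end{prop}

\begin{proof}
Let $\XX$ be the family of the Davis realizations of all buildings of type $(W,S)$, of finite thickness or not. We check the hypotheses of Corollary \ref{fill}, with uniform constants.

\smallskip\noindent\textit{Flat rank.} Given a sequence of pointed buildings and an ultrafilter, consider the sequences of chambers at bounded distance from the base chambers, modulo equality almost everywhere. With the limit of the $W$-distances, they form a building of type $(W,S)$. Its realization is the ultralimit of the realizations, since distances are computed in apartments. By Caprace and Haglund \cite[Theorem E]{CH}, the maximal dimension of a flat in any member of $\XX$ is $r$. So $\XX$ has flat rank $r$.

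\smallskip\noindent\textit{Partitions.} Let $F\subset X$ be finite, and choose a chamber $c_x$ containing each $x\in F$. If $d(x,y)\leq1$, join $c_x$ to $c_y$ by a gallery of length at most $l_0=l_0(W,S)$. Let $F'$ be the finite set of all chambers used. Apply Proposition \ref{partitions} to a rescaled copy of $\Sigma$. It gives a random partition of $\rho(F')$ into uniformly bounded pieces, separating adjacent elements with probability at most $\theta/l_0$. Pull it back to $F'$, and split each piece into its gallery-connected components. These are uniformly bounded by Lemma \ref{components}. If $d(x,y)\leq1$, the chambers $c_x$ and $c_y$ are separated with probability at most $\theta$.

\smallskip\noindent\textit{Remaining constants.} The inclusion of the vertex set in $X$ is a quasi-isometry with uniform constants, because both metrics are computed in apartments. Finally, for every $M$ there is $M'$ such that, in every member of $\XX$, an integral reduced cycle of norm and diameter at most $M$ bounds an integral chain of norm and diameter at most $M'$. Otherwise a sequence of counterexamples would define a cycle in the limit building. This building is contractible, so the cycle would bound a finite chain, which could be copied into almost every term of the sequence. Using these integral fillings in Lemma \ref{straight} gives uniform bounds for $\st$.
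\end{proof}

\subsection{Cohomology in degree equal to the flat rank}

To obtain a summable cycle, we spread a flat of $\Sigma$ over the building. For this we use the averaging operator that L\'opez Neumann applies to top-dimensional cycles in \cite{LN}, following Gromov and Dymara.

\begin{thm}\label{buildings}
There is $C=C(W,S)$ with the following property. Let $X$ be the Davis realization of a regular building of type $(W,S)$ and finite thickness $\mathbf q+1$, with $\mathbf q\geq2$. For all $p>C\log q_{\max}$, we have $\ell^p\overline{H^r}(X)\neq\{0\}$ and $\ell^pH^k(X)=\{0\}$ for all $k>r$.
\end{thm}

\begin{proof}
The complex $X$ is a model. By Proposition \ref{uniform}, the number $\eta$ in \eqref{constants} depends only on $(W,S)$. A spherical residue of type $T$ has $\sum_{w\in W_T}q_w$ chambers, so $\Delta$ can be taken to be a fixed power of $q_{\max}$. Thus $p_0\leq C\log q_{\max}$, and Theorem \ref{vanishing} gives the vanishing.

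By the flat torus theorem \cite[II.7.1]{BH}, there is a quasi-isometric embedding $\psi$ of $\ze^r$ in the vertex set of $\Sigma$. Define $\pi$ on this vertex set by \eqref{mcshane}. Let $Q_\infty$ be the fundamental cycle of the standard triangulation of $\re^r$, and set $z=\st\psi_*Q_\infty$. This is a locally finite cycle of $\Sigma$ with bounded coefficients, supported at bounded distance from $\psi(\ze^r)$. Formula \eqref{degree} remains valid with $\omega_0$ in place of $\omega$, and its last two terms then vanish for large $R$. Hence $\omega_0(\pi_*z)=1$.

Orient all simplices by inclusion of residues. For a simplex $\sigma$ of $\Sigma$, set
\[
\rho^*\sigma=\frac1{|\rho^{-1}(\sigma)|}\sum_{\rho(\tau)=\sigma}\tau.
\]
Let $w(\sigma)$ be the shortest element of the smallest residue in the flag $\sigma$. Projecting $c_0$ to the smallest residue of $\tau$ identifies $\rho^{-1}(\sigma)$ with the set of chambers $\rho^{-1}(w(\sigma))$. If $\sigma'$ is a face of $\sigma$, the face map $\rho^{-1}(\sigma)\to\rho^{-1}(\sigma')$ becomes the map taking a chamber to its $w(\sigma')$-ancestor. All its fibres have $q_{w(\sigma)}/q_{w(\sigma')}$ elements. So $\rho^*$ commutes with $\partial$, and $\tilde z=\rho^*z$ is a cycle of $X$ with $\rho_*\tilde z=z$. Moreover,
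\[
\|\tilde z\|_{p'}^{p'}=\sum_\sigma|z(\sigma)|^{p'}q_{w(\sigma)}^{1-p'}<\infty,
\]
because $q_w\geq2^{l(w)}$ and the support of $z$ has polynomial growth.

We apply Proposition \ref{reduced} to $\tilde z$ and $\pi\circ\rho$, taking for $o$ the vertex defined by $c_0$. The map $\rho$ preserves distances from $o$, and the $\ell^1$-norm of $\tilde z$ on $\rho^{-1}(\sigma)$ is $|z(\sigma)|$. This gives (a). Condition (b) holds because $\pi\psi$ is at bounded distance from the identity, and (c) holds because $\omega_0(\pi_*\rho_*\tilde z)=1$.
\end{proof}

\begin{cor}\label{growth}
In the setting of Theorem \ref{buildings}, we have $P(X)=1$ if $\vcd_\re(W)=r$. Otherwise,
\[
1+\frac{\log q_{\min}}{e(W)}\leq P(X)\leq C\log q_{\max}.
\]
\end{cor}

\begin{proof}
Let $n=\vcd_\re(W)$. We have $n\geq r$, since $W$ contains $\ze^r$. By \cite[Corollary 4.9]{LN}, $\ell^pH^k(X)=\{0\}$ for all $k>n$ and all $p$, which settles the case $n=r$. If $n>r$, then $W$ is not virtually abelian, so $e(W)>0$. The same corollary gives $\ell^p\overline{H^n}(X)\neq\{0\}$ for $1<p<1+e_{\mathbf q}(W)^{-1}$, where the weighted growth rate satisfies $e_{\mathbf q}(W)\leq e(W)/\log q_{\min}$ \cite[Section 2.3]{LN}. This proves the lower bound. The upper bound is Theorem \ref{buildings}.
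\end{proof}

\end{document}
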